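\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{subsection}

\begin{document}

\title{Real algebraic models of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

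\begin{abstract}
An arithmetic group is shown to be realized on the real points of a smooth algebraic variety, with its Hecke correspondences given by finite \'etale correspondences, if and only if it is a factor of the fixed group of an anti-holomorphic involution of a Hermitian group. The variety may have any dimension and any Kodaira dimension. For $\mathbf{SL}(n)$ over a number field $F$, with $n\ge3$, such a model exists exactly when $F$ is totally real or CM. For $n=2$ the fields are also determined, and by triality they include every totally imaginary quartic field.
\end{abstract}
\maketitle

\section{Introduction}

Let $\bH$ be a simply connected, almost $\Q$-simple algebraic group such that $\bH(\R)$ is not compact. Let $D$ be its symmetric space and let $\Gamma\subset\bH(\Q)$ be a torsion-free arithmetic subgroup. When $D$ is Hermitian, the arithmetic theory of $\Gamma\bs D$ rests on two facts: (a) it is a quasi-projective variety, and (b) its Hecke correspondences are finite \'etale algebraic correspondences.

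When $D$ is not Hermitian one may hope to recover (a) and (b) on the real points of a variety. Goresky and Tai \cite{GT1} did this for the cone $C_n$ of positive definite matrices: its quotient by the principal congruence subgroup of level $4m$ in $\mathbf{GL}(n,\Z)$ is a component of the real locus of the Siegel modular variety $\Gamma(4m)\bs\mathfrak h_n$. They treated Bianchi groups in \cite{GT2}. There is a similar construction whenever a Hermitian group $\bG$ has an anti-holomorphic involution $\tau$; see \cite{Sh,Ja,Le}. Bakker, Klingler and Tsimerman \cite[\S1]{BKT} ask for real algebraic structures, with algebraic Hecke correspondences, on all arithmetic quotients, and they remark that no general construction is known.

In this paper we determine when (a) and (b) can be recovered. We allow any smooth real variety $Y$, of any dimension, and any component $M$ of $Y(\R)$. We do not require $M$ to be locally symmetric. We ask only that $\Gamma$ be a normal subgroup of $\pi_1(M)$ and that the Hecke correspondences extend to finite \'etale correspondences of $Y$ (Definition \ref{def-model}). The main result, Theorem \ref{thm-main}, states that {\it such a model exists if and only if $\bH$ is isogenous to a factor of some $\bG^\tau$, and that a finite cover of every model maps onto the locally symmetric variety of such a group $\bG$}. It has the following consequences (\S\ref{sec-SL}).
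\begin{enumerate}
\item For $n\ge3$, the group $\mathbf{SL}(n)$ over a number field $F$ has a model if and only if $F$ is totally real or CM.
\item The group $\mathbf{SL}(2)$ over $F$ has a model if and only if $F$ has degree at most $2$ over a totally real field, or is a totally imaginary quartic extension of one.
\item An arithmetic Kleinian group has a model if and only if its invariant trace field is quadratic over a totally real field.
\item For $n=3$ and $n\ge5$, the variety of Goresky and Tai is universal: every model of $\mathbf{SL}(n)$ over $\Q$ has a finite cover which maps onto it. In particular the cone $C_n$ cannot be replaced by $\mathbf{SL}(n,\R)/\mathbf{SO}(n)$.
\end{enumerate}
The fields in (1) are those over which Galois representations were constructed in \cite{HLTT,Sc}, so for $n\ge3$ real varieties of this kind reach no further fields. The quartic models in (2) appear to be new. They realize quotients of a product of two hyperbolic $3$-spaces on sixfolds of type $D_4$.

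The main difficulty is that no Hermitian group, and no linear representation of $\pi_1(Y(\C))$, is given in advance. We first pass to a quotient of general type of the tower of finite covers of $Y$ (\S\ref{sec-tower}). The Hecke correspondences preserve a Bergman metric on this quotient, so they generate a Lie group of isometries (\S\ref{sec-Bergman}). A harmonic map shows that the noncompact semisimple part of this group is Hermitian (\S\ref{sec-harmonic}). Smith theory in families then identifies $\bH$ inside it (\S\ref{sec-real}). Towers of function fields were introduced for such questions by Piatetski-Shapiro and Shafarevich \cite{PS}, and the use of Hecke correspondences together with a Bergman metric is due to Kazhdan \cite{Ka}. Sections \ref{sec-Bergman} and \ref{sec-harmonic} adapt the methods of Nadel \cite{Na}, Frankel \cite{Fr}, and Farb and Weinberger \cite{FW}, which concern compact manifolds whose universal cover has a non-discrete group of symmetries.

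Two qualifications are needed. First, the correspondences are required to be \'etale on the complex variety, as they are in the examples above. We do not settle the question of \cite{BKT} for correspondences which ramify away from the real points. Second, \S\ref{sec-tower} uses two theorems from recent preprints, stated in \S\ref{subsec-inputs}. They are not needed if some finite \'etale cover of $Y$ is of general type.

\section{Hecke correspondences}

\subsection{}
The group $\bH$ will always be as in the introduction. Let $Y$ be a smooth, geometrically connected, quasi-projective variety over $\R$. Let $M$ be a connected component of $Y(\R)$, with universal cover $\varpi:\wt M\to M$. We say that a homeomorphism $g$ of $\wt M$ is {\it algebraic} if there exist a complex variety $C$, finite \'etale morphisms $c_1,c_2:C\to Y_\C$, and a continuous map $\iota:\wt M\to C$ such that $c_1\iota=\varpi$ and $c_2\iota=\varpi g$.

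\begin{defn}\label{def-model}
A {\it real algebraic model} of $\bH$ is a pair $(Y,M)$ together with an action of $\bH(\Q)$ on $\wt M$ by algebraic homeomorphisms, such that the elements which act by deck transformations form an arithmetic subgroup $\Gamma$ whose image in $\pi_1(M)$ is normal.
\end{defn}

The case of most interest is $\pi_1(M)=\Gamma$. Normality permits extra factors, such as the units of a central torus. Some condition of this sort is needed, because every $\bH$ embeds in some $\mathbf{SL}(n)$ and hence acts on $C_n$.

\subsection{Hermitian pairs}\label{subsec-pairs}
Let $\bG$ be an adjoint semisimple $\Q$-group, with no $\Q$-factor whose real points are compact. Suppose that its symmetric space $\cD$ has an invariant complex structure, and that $\tau$ is an involution of $\bG$ over $\Q$ which is anti-holomorphic on $\cD$. We call $(\bG,\tau)$ a {\it Hermitian pair}. We say that $\bH$ {\it occurs} in $(\bG,\tau)$ if there is a $\Q$-isogeny from $\bH$ onto a normal subgroup of $(\bG^\tau)^0$.

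In this case let $\Delta\subset\bG(\Q)\cap\bG(\R)^0$ be a neat, $\tau$-stable arithmetic group. By the theorems of Baily and Borel and of Borel \cite{Bo}, the quotient $S=\Delta\bs\cD$ is a quasi-projective variety on which $\tau$ defines a real structure. The space $T=\Delta^\tau\bs\cD^\tau$ is a component of $S(\R)$, and $\bH(\Q)$ acts algebraically on $\wt T=\cD^\tau$ through the Hecke correspondences of $S$. Since $\Delta$ is neat, $\Delta^\tau$ lies in $(\bG^\tau)^0$, so it acts on $\bH$ by conjugation and preserves the inverse image of $\Delta$. Thus $(S,T)$ is a model of $\bH$.

\begin{thm}\label{thm-main}
The group $\bH$ has a real algebraic model if and only if it occurs in a Hermitian pair. More precisely, let $(Y,M)$ be a model. After $Y$ is replaced by a finite \'etale cover, there exist a model $(S,T)$ as in \S\ref{subsec-pairs} and a surjective real morphism $\phi:Y\to S$ such that
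\begin{enumerate}
\item $\phi|M$ lifts to a map $\wt M\to\cD^\tau$ which is equivariant for a subgroup of finite index in $\bH(\Q)$;
\item the image of $\pi_1(M)$ has finite index in $\pi_1(T)$.
\end{enumerate}
If $\wt M=D$ with its usual action, then $\phi$ is finite \'etale and $D=\cD^\tau$.
\end{thm}

The proof will be completed in \S\ref{subsec-mainproof}. Until then we fix a model $(Y,M)$.

\subsection{}\label{subsec-lift}
Let $\wt Y$ be the universal cover of $Y(\C)$, with deck group $\Pi$. The symbols $\Pi',\Pi''$ will denote subgroups of finite index in $\Pi$. Fix a lift $j:\wt M\to\wt Y$. If $g$ is algebraic then suitable lifts of $c_1$ and $c_2$ give a biholomorphic map $\tilde g$ of $\wt Y$ with $\tilde gj=jg$. It is unique because $M$ is totally real of maximal dimension. It commensurates $\Pi$ and it induces algebraic isomorphisms between finite covers of $Y_\C$. In this way $\bH(\Q)$ acts on $\wt Y$, and $\Gamma$ is the inverse image of $\Pi$.

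Complex conjugation lifts to an involution $\tau$ of $\wt Y$ with $\tau j=j$. It normalizes $\Pi$, and by uniqueness it commutes with $\bH(\Q)$ and with $\pi_1(M)$. If $\tau$ normalizes $\Pi'$ then $\Pi'\bs\wt Y$, with the image of $\wt M$, is again a model. These are the covers meant in Theorem \ref{thm-main}.

Fix an integral structure on $\bH$. For large primes $p$ we have $\Gamma\subset\bH(\Z_p)$, and $\bH(\F_p)$ is perfect and is generated by elements of order $p$. Call a subgroup of $\Gamma$ {\it $p$-full} if it maps onto $\bH(\F_p)$. This property passes to the commutator subgroup, and to every subgroup of index less than $p$.

\begin{lem}\label{lem-H}
Let $\Lambda$ be a subgroup of finite index in $\bH(\Q)$.
\begin{enumerate}
\item A normal subgroup of $\Lambda$ is finite or has finite index.
\item A homomorphism $\Lambda\to\mathbf{GL}(r,\C)$ agrees with a rational representation of $\bH$ on a subgroup of finite index.
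\item A homomorphism from $\Lambda$ into a finitely generated subgroup of $\mathbf{GL}(r,\C)$ has finite image.
\item There exists $p_0$, independent of $\Lambda$, such that $\Gamma\cap\Lambda$ is $p$-full for all $p\ge p_0$.
\item For each large $p$ there exists $\lambda\in\bH(\Q)$ such that $\Gamma\cap\lambda\Gamma\lambda^{-1}$ is not $p$-full.
\end{enumerate}
\end{lem}

\subsection{Proof}
Parts (1) and (2) are theorems of Margulis \cite[Ch.~VIII, Theorems A and B]{Ma}, applied to the set of all places. By strong approximation the closure of $\Lambda$ in the finite adelic group has finite index. At a prime of good reduction, $\bH(\Q_p)$ is generated by unipotent elements and has no proper subgroup of finite index, so it lies in this closure. Hence $\Lambda\cap\bH(\Z)$ maps onto $\bH(\F_p)$. This gives (4) as soon as $p$ also exceeds the index of $\Gamma\cap\bH(\Z)$ in $\bH(\Z)$.

For (5), take $\lambda$ to be $p$-adically close to $\chi(p)$, where $\chi$ is a nontrivial cocharacter over $\Z_p$. Then $\bH(\Z_p)\cap\lambda\bH(\Z_p)\lambda^{-1}$ reduces into a proper parabolic subgroup.

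In (3) we may assume, by (2), that the homomorphism is rational. Its traces on $\Lambda$ are algebraic numbers lying in a finitely generated ring. A homomorphism from this ring to $\overline\Q$ sends each of them to a conjugate, so they are all integral over one ring $\Z[1/N]$. Choose a large prime $p$ at which $\bH$ splits. The trace is $p$-adically bounded on the dense subgroup $\Lambda\subset\bH(\Q_p)$, hence on a split maximal torus. So the representation is trivial. \qed

\section{Towers of function fields}\label{sec-tower}

\subsection{}
Let $\cK$ be the union of the function fields of the complex varieties $\Pi'\bs\wt Y$. It is a field of meromorphic functions on $\wt Y$. The groups $\Pi$ and $\bH(\Q)$ act on it, and $\tau$ acts by $f\mapsto\overline{f\circ\tau}$. A subfield $\cF$ containing $\C$ is {\it stable} if it is preserved by these actions and is algebraically closed in $\cK$. The fixed field $\cF^{\Pi'}$ is then finitely generated. Let $Z_{\Pi'}$ be a smooth projective variety with this function field.

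For $\Pi'$ normal in $\Pi$, let $\Gamma(\cF,\Pi')$ be the subgroup of $\Gamma$ which fixes $\cF^{\Pi'}$ pointwise. A stable field $\cF$ is {\it essential} if, for infinitely many $p$, one of the groups $\Gamma(\cF,\Pi')$ fails to be $p$-full. The field $\cK$ is essential: use Lemma \ref{lem-H}(5) and take $\Pi'\subset\Pi\cap\lambda\Pi\lambda^{-1}$. We also note that
\begin{equation}\label{eqn-moves}
\text{\it if $\cF$ is essential, no subgroup of finite index in $\bH(\Q)$ fixes $\cF^\Pi$.}
\end{equation}
Indeed, such a subgroup would act on each Galois extension $\cF^{\Pi'}/\cF^\Pi$ through a finite group. By Lemma \ref{lem-H}(4), every $\Gamma(\cF,\Pi')$ would then be $p$-full for $p\ge p_0$. The object of this section is the following.

\begin{prop}\label{prop-general}
There is an essential field $\cF$ such that some $Z_{\Pi'}$ is of general type.
\end{prop}

\subsection{}\label{subsec-inputs}
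If a finite \'etale cover of $Y$ is of general type we may take $\cF=\cK$. In general we use the following results.

(A) {\it A projective $\Q$-factorial klt pair $(W,B)$ over $\C$, with $B$ rational and $K_W+B$ pseudo-effective, has a minimal model on which $K+B$ is semiample} \cite{OA1,OA2}.

(B) {\it If $W$ is a projective klt variety with $K_W\sim_\Q0$, then the fundamental group of its regular locus is virtually abelian} \cite{FGSW}.

We need (B) only for the profinite completion, where it also follows from \cite{GKP} and \cite{OA3}.

\subsection{}\label{subsec-Z}
A stable field $\cF$ has the following geometric description. By generic smoothness and generic local triviality \cite{Ve}, there exist a dense open set $Y^\circ\subset Y$ and a smooth affine variety $Z^\circ$ with function field $\cF^\Pi$, both defined over $\R$, such that $Y^\circ\to Z^\circ$ is smooth and is a topological fiber bundle. Its fibers are connected because $\cF^\Pi$ is algebraically closed in $\cK^\Pi$. Let $\wt Y^\circ\subset\wt Y$ be the inverse image of $Y^\circ$, and let $\wt Z$ be the space of connected components of the fibers of $\wt Y^\circ\to Z^\circ$. Then $\wt Z\to Z^\circ$ is a connected regular covering, whose deck group $P$ is a quotient of $\Pi$. The map $\Pi'\bs\wt Y^\circ\to\Pi'\bs\wt Z$ has connected fibers, so the function field of $\Pi'\bs\wt Z$ is $\cF^{\Pi'}$. In particular $\cF$ is unramified over $Z^\circ$.

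By a {\it Zariski open} subset of $\wt Z$ we mean the inverse image of a nonempty Zariski open subset of some $\Pi'\bs\wt Z$. If we shrink $Y^\circ$ and $Z^\circ$, or replace $\Pi$ by $\Pi'$, then $\wt Z$ is at worst replaced by a Zariski open subset. For a connected complex manifold remains connected when a proper analytic subset is removed. Consequently $\tau$ and $\bH(\Q)$ act on $\wt Z$ by isomorphisms between Zariski open subsets (anti-holomorphic, in the case of $\tau$), compatibly with their actions on $\wt Y$ and on $\cF$.

\begin{lem}\label{lem-zero}
Let $W$ be a complex variety and let $W_1,W_2,\ldots$ be an increasing sequence of finite Galois covers of $W$, all \'etale over one dense open set. If $W$ and all the $W_i$ have Kodaira dimension zero, then $\varprojlim\Gal(W_i/W)$ is virtually abelian.
\end{lem}

\subsection{Proof}
The statement is birational. By (A) we may take $W$ to be projective, $\Q$-factorial and terminal, with $K_W\sim_\Q0$, and take each $W_i$ to be normal. Only finitely many prime divisors of $W$ ramify in the tower. Let $B$ be their sum and choose $i$ so that all of them ramify in $W_i$. Let $V$ be a resolution of $W_i$, with $q:V\to W$, and write $K_V=q^*K_W+R$.

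The divisor $R$ is effective. It contains every $q$-exceptional divisor because $W$ is terminal. It contains the other components of $q^*B$ because the cover is Galois and is ramified along $B$. Therefore $\kappa(W,B)\le\kappa(V,R)=0$.

Apply (A) to $(W,\epsilon B)$ for a small rational $\epsilon>0$. We obtain a birational contraction $W\dashrightarrow W'$ such that the image of $B$ is semiample of Iitaka dimension zero, and hence is zero. So $W'$ is klt, $K_{W'}\sim_\Q0$, and no divisor of $W'$ ramifies in the tower. By purity the covers are \'etale over the regular locus of $W'$. Now apply (B). \qed

\subsection{}\label{subsec-fibers}
Let $\cE\subset\cF$ be stable fields and let $k$ be an algebraic closure of $\cE$. As an abstract field, $k$ is isomorphic to $\C$. Since $\cE$ is algebraically closed in $\cF$, the ring $k\otimes_{\cE}\cF$ is a field. Its subfield $k\cF^{\Pi'}$ is the function field of the geometric generic fiber $W_{\Pi'}$ of $Z_{\Pi'}$ over $\cE^{\Pi'}$. By \S\ref{subsec-Z}, the covers $W_{\Pi''}$ of a given $W_{\Pi'}$ are all \'etale over one dense open set. For $\Pi'$ normal in $\Pi$ we have
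\begin{equation}\label{eqn-Gal}
\Gal(W_{\Pi'}/W_\Pi)=\Gal(\cF^{\Pi'}/\cF^{\Pi'}\cap\cE\cF^\Pi).
\end{equation}

\begin{lem}\label{lem-descend}
Suppose that $\cF$ is essential and that each group {\rm(\ref{eqn-Gal})} has an abelian subgroup of index at most $J$, where $J$ is independent of $\Pi'$. Then $\cE$ is essential.
\end{lem}

\subsection{Proof}
Given $\Pi'$, choose a normal $\Pi''$ so that $\cF^{\Pi'}\cap\cE\cF^\Pi\subset\cE^{\Pi''}\cF^\Pi$. Then $\Gamma(\cE,\Pi'')$ acts on $\cF^{\Pi'}$ through (\ref{eqn-Gal}). So it has a subgroup of index at most $J$ whose commutator subgroup lies in $\Gamma(\cF,\Pi')$. For large $p$ it follows that if $\Gamma(\cE,\Pi'')$ is $p$-full, then so is $\Gamma(\cF,\Pi')$. \qed

\subsection{Proof of Proposition \ref{prop-general}}
Choose an essential field $\cF$ of least transcendence degree.

Suppose that every $Z_{\Pi'}$ is uniruled. Let $E_{\Pi'}\subset\cF^{\Pi'}$ be the function field of its maximal rationally connected quotient. This subfield is algebraically closed in $\cF^{\Pi'}$, and it is functorial for dominant rational maps \cite[IV.5]{Kol}. So the union $\cE$ of the $E_{\Pi'}$ is a stable field of smaller transcendence degree. For small $\Pi'$ the transcendence degree of $E_{\Pi'}$ is constant, so $E_{\Pi'}=\cE^{\Pi'}$ and $W_{\Pi'}$ is rationally connected. By Prokhorov and Shramov \cite{PrS} and Birkar \cite{Bi}, a finite group of birational transformations of a rationally connected variety has an abelian subgroup whose index is bounded in terms of the dimension. Then $\cE$ is essential by Lemma \ref{lem-descend}, which is a contradiction.

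Hence $Z_{\Pi'}$ is not uniruled when $\Pi'$ is small. Its canonical class is pseudo-effective \cite{BDPP}, so $\kappa(Z_{\Pi'})\ge0$ by (A). Now let $E_{\Pi'}$ be the function field of the base of the Iitaka fibration. Pluricanonical forms pull back under generically finite maps, so these fields also increase to a stable field $\cE$. For small $\Pi'$ we again have $E_{\Pi'}=\cE^{\Pi'}$, and $\kappa(W_{\Pi'})=0$. By Lemmas \ref{lem-zero} and \ref{lem-descend}, the field $\cE$ is essential. Therefore $\cE=\cF$, which means that $Z_{\Pi'}$ is of general type. \qed

\section{The Bergman metric}\label{sec-Bergman}

\subsection{}
Fix $\cF$ as in Proposition \ref{prop-general} and keep the notation of \S\ref{subsec-Z}. The dimension $d$ of $Z^\circ$ is positive by (\ref{eqn-moves}).

\begin{prop}\label{prop-X}
There exist a $P$-invariant open set $U\subset\wt Z$, with proper analytic complement, and a connected K\"ahler manifold $X$ containing $U$ as a dense open subset, such that the actions of $P$, $\bH(\Q)$ and $\tau$ extend to isometric actions on $X$. They preserve a nonzero Radon measure $\mu$ for which $\mu(X-U)=0$ and $\mu(P\bs X)<\infty$.
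\end{prop}

\subsection{Proof}
Consider all forms on $\wt Z$ of the shape
\[ \nu=\bigl(|s_0|^2+\cdots+|s_r|^2\bigr)^{1/m},\qquad s_i\in H^0(Z_{\Pi'},mK), \]
with $\Pi'$, $m$ and $r$ arbitrary, which satisfy $(dd^c\log\nu)^d\ge\nu$ wherever $\nu\ne0$. Let $\mu$ be their pointwise supremum. Pluricanonical forms are birational invariants, so $\mu$ is invariant under $P$, $\bH(\Q)$ and $\tau$. By the Ahlfors--Schwarz lemma for volume forms \cite[\S2.4]{Kob}, the pullback of any such $\nu$ to a polydisc is at most $c_d$ times the Poincar\'e volume form. So $\mu$ is locally bounded. The same estimate applies to the punctured polydiscs in a normal crossing compactification of $Z^\circ$. Their Poincar\'e volume is finite near the boundary, so $\mu(Z^\circ)<\infty$.

On a variety $Z_{\Pi'}$ of general type write $mK=A+E$, with $A$ very ample and $E$ effective. Take for the $s_i$ a basis of $H^0(A)$, multiplied by an equation of $E$ and by a small constant. This gives one of our forms, say $\nu_0$. After shrinking $Z^\circ$ we may assume that $\nu_0>0$ and that $\omega_0=dd^c\log\nu_0$ is a K\"ahler form on $\wt Z$.

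Let $\mathcal H_l$ be the space of holomorphic $l$-canonical forms $s$ on $\wt Z$ with
\[ \int_{\wt Z}|s|^2\mu^{1-l}<\infty. \]
Since $\mu$ is locally bounded, this is a Hilbert space with a reproducing kernel, and a square integrable form on a Zariski open set extends to $\wt Z$. Thus our transformations act isometrically on $\mathcal H_l$. They preserve $\mathcal B=\sum|e_i|^2$, where $\{e_i\}$ is an orthonormal basis.

We claim that for large $l$ the space $\mathcal H_l$ generates the $1$-jets at a given point $z$. Take coordinates $w$ centered at $z$ and a cut-off function $\chi$ equal to $1$ near $z$. Set $\varphi=(d+1)\chi\log|w|^2$. For large $l$, the metric $\nu_0^{1-l}e^{-\varphi}$ on $(l-1)K$ has curvature at least $\omega_0$. The manifold $\wt Z$ is Stein, because it covers an affine variety. So for any local holomorphic $l$-canonical form $f$, the $L^2$ estimate of H\"ormander and Demailly \cite{De} gives a solution of $\bar\partial u=\bar\partial(\chi f)$ with $\int|u|^2\nu_0^{1-l}e^{-\varphi}<\infty$. Then $u$ vanishes to second order at $z$. Since $\mu\ge\nu_0$, the form $\chi f-u$ lies in $\mathcal H_l$, which proves the claim.

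Let $U$ be the set of points at which $\mathcal H_l$ generates the $1$-jets. Its complement is analytic, and $dd^c\log\mathcal B$ is a K\"ahler form on $U$. Each of our transformations is an isometry between complements of proper analytic subsets of $U$. The removal of such a subset does not change the distance function. So the transformations extend to isometries of the metric completion of $U$, in which $U$ is open. Let $X$ be the union of the translates of $U$ under the countable group which they generate. The transition maps between the translates are continuous, so the complex structures agree by Riemann's extension theorem. The metric and the measure extend by invariance, and $X-U$ has measure zero. \qed

\subsection{}\label{subsec-G}
The isometry group of $X$ is a Lie group which acts properly. This does not require completeness \cite[I.4 and VI.3]{KN}. The subgroup $P$ is discrete, since it acts freely and properly on $U$.

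Let $\mathcal G$ be a closed subgroup which contains $P$ and preserves $\mu$. Then $P$ is a lattice in $\mathcal G$. To see this, take a compact set $C\subset X$ with $\mu(C)>0$, and use left Haar measure on $\mathcal G$. The theorem of Fubini gives
\[ \operatorname{vol}(P\bs\mathcal G)\,\mu(C)=\int_{P\bs X}\operatorname{vol}\{g\mid x\in gC\}\,d\mu(x). \]
The integrand is at most the volume of the compact set $\{g\mid gC\cap C\neq\emptyset\}$. So $P\bs\mathcal G$ has finite volume, which also forces $\mathcal G$ to be unimodular.

For $\Lambda$ of finite index in $\bH(\Q)$, let $L$ be the group of transformations of $\wt Y$ generated by $\Pi$ and $\Lambda$. Let $\mathcal G$ be the closure of its image in the isometry group, and let $G=\mathcal G^0$. Choose $\Lambda$ so that $\dim G$ is as small as possible. Then $G$ does not change when we {\it shrink} $\Lambda$, that is, replace it by a subgroup of finite index. The open subgroup $PG$ contains a lattice, so it has finite index in $\mathcal G$. After shrinking $\Lambda$ we may assume that $\mathcal G=PG$. The group $P_0=P\cap G$ is a lattice in $G$, and $\tau$ normalizes $G$.

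Let $\mathfrak s$ be the largest semisimple quotient without compact factors of $\mathfrak g=\operatorname{Lie}(G)$. Let $\rho$ denote the adjoint action of $\mathcal G$ and $\tau$ on $\mathfrak s$, and set $\overline G=\rho(G)=\Aut(\mathfrak s)^0$. The image of a lattice of $G$ is a lattice in $\overline G$; see \cite[5.17 and 8.27]{Ra} and \cite{Ge}. The group $\rho(P)$ normalizes the lattice $\rho(P_0)$, so it is a lattice in $\Aut(\mathfrak s)$.

\begin{prop}\label{prop-kernel}
The restriction of $\rho$ to $\Lambda$ has finite kernel.
\end{prop}

\subsection{Proof}
Suppose not. By Lemma \ref{lem-H}(1) we may shrink $\Lambda$ so that $\rho(\Lambda)=1$. Then $\rho(L)=\rho(P)$ is discrete and its closure contains $\overline G$. Hence $\mathfrak s=0$, and $G$ is amenable. So is its discrete subgroup $P_0$. By the Tits alternative $\Ad(P_0)\subset\mathbf{GL}(\mathfrak g)$ is virtually solvable.

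Let $\mathbf P_0\subset\mathbf P$ be the Zariski closures of $\Ad(P_0)$ and $\Ad(P)$. The homomorphism
\[ \Lambda\longrightarrow PG/G=P/P_0\longrightarrow\mathbf P/\mathbf P_0 \]
takes values in a finitely generated linear group, so its image is finite by Lemma \ref{lem-H}(3). Since $\Gamma$ maps into $P$, it follows that $\Ad(\Gamma\cap\Lambda)$ is virtually solvable. But $\Gamma$ is not virtually solvable, so $\Ad|\Lambda$ has infinite kernel. We may therefore shrink $\Lambda$ until it centralizes $G$.

If $\lambda\in\Lambda$ acts as $\pi g\in PG$ and $\gamma\in\Gamma\cap\Lambda$, then $\lambda\gamma\lambda^{-1}$ acts as $\pi\gamma\pi^{-1}\in P$. So the normal closure of $\Gamma\cap\Lambda$ in $\Lambda$ maps into $P$, and it fixes $\cF^\Pi$. It has finite index by Lemma \ref{lem-H}(1), and this contradicts (\ref{eqn-moves}). \qed

\section{The harmonic map}\label{sec-harmonic}

\subsection{}
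Let $\cD$ be the symmetric space of $\overline G$. We regard it as the space of Cartan involutions of $\mathfrak s$, so that $\Aut(\mathfrak s)$ acts on it.

\begin{prop}\label{prop-h}
The space $\cD$ has an invariant complex structure for which there is a holomorphic map $h:\wt Y\to\cD$, generically submersive and equivariant under $L$ and $\tau$. Moreover $\cD$ is the symmetric space of a Hermitian pair $(\bG,\tau)$, and $\rho(\Pi)$ is commensurable with $\bG(\Z)$. After $\Lambda$ is shrunk, $\rho|\Lambda$ is induced by a $\Q$-homomorphism $\bH\to\bG^\tau$ with finite kernel.
\end{prop}

We will use two known theorems. The first is due to Mochizuki \cite{Mo1}, \cite[Appendix]{Mo2}, following Corlette and Jost and Zuo. {\it A Zariski dense representation in $\overline G$ of the fundamental group of a smooth quasi-projective variety admits exactly one equivariant pluriharmonic map to $\cD$ which is tame and pure imaginary.} The last condition says that the eigenvalues of the Higgs field have at most logarithmic poles at infinity, with imaginary residues. It is preserved by pullback, and it holds whenever the Higgs field is nilpotent.

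The second is due to Carlson and Toledo \cite{CT}. {\it Let $\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition of a noncompact simple Lie algebra other than $\mathfrak{sl}(2,\R)$, and let $\mathfrak a\subset\mathfrak p_\C$ be an abelian subspace of dimension at least $\frac12\dim\mathfrak p$. Then the algebra is Hermitian and $\mathfrak a$ is $\mathfrak p^+$ or $\mathfrak p^-$.}

\subsection{Proof}
Choose $\Pi'$ so that $\rho(\Pi')\subset\overline G$. This lattice is Zariski dense, so Mochizuki's theorem on $\Pi'\bs\wt Z$ gives a pluriharmonic map $f:\wt Z\to\cD$. For $g\in L$, the maps $f$ and $\rho(g)^{-1}fg$ satisfy the conditions of that theorem on a Zariski open subset of a common finite cover. So they are equal. It follows that $f$ extends to an $L$-equivariant map $X\to\cD$, which is $G$-equivariant by continuity. In particular $f$ is a submersion.

Let $f_i:X\to\cD_i$ be the component belonging to a simple ideal $\mathfrak s_i\subset\mathfrak s$. Its Higgs field $\theta=\partial f_i$ satisfies $[\theta,\theta]=0$ and $d^\nabla\theta=0$. So at each point, $\mathfrak a=\theta(T^{1,0}X)$ is an abelian subspace of $\mathfrak p_\C$, and $\mathfrak a+\bar{\mathfrak a}=\mathfrak p_\C$. If $\mathfrak s_i\ne\mathfrak{sl}(2,\R)$ we conclude that $\mathfrak a=\mathfrak p^\pm$.

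Now let $\mathfrak s_i=\mathfrak{sl}(2,\R)$, so that $\mathfrak a$ is a line. Suppose that at some point it is neither $\mathfrak p^+$ nor $\mathfrak p^-$. Nearby we may write $\theta=\alpha\otimes\xi$, where $\alpha$ is a $1$-form and $\xi$ has square length $1$ for the complexified Killing form. Pairing the equation $d^\nabla\theta=0$ with $\xi$ gives $d\alpha=0$. The form $\alpha$ is canonical up to sign, so it is invariant under the vector fields $u\in\mathfrak g$. By Cartan's formula each $\alpha(u)$ is locally constant, and therefore $\alpha([u,v])=0$. So $df_i$ kills $[\mathfrak g,\mathfrak g]$. This is impossible, because $[\mathfrak g,\mathfrak g]$ maps onto $\mathfrak s_i$.

Since $X$ is connected, each $f_i$ is holomorphic for one invariant complex structure on $\cD_i$. The map $\rho(\tau)f\tau$ is equivariant, and it is holomorphic for some invariant complex structure on $\cD$. Its Higgs field is thus nilpotent, so it equals $f$ by uniqueness. As $f$ is a submersion, $\rho(\tau)$ is anti-holomorphic. Realize $\cD$ as the open unit ball of a norm. By Riemann's extension theorem and the maximum principle, the composition $\wt Y^\circ\to\wt Z\to\cD$ extends to the required map $h$.

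The group $\rho(L)$ commensurates $\rho(\Pi)$, and its closure contains $\overline G$. By the commensurator criterion of Margulis \cite[Ch.~IX]{Ma}, each irreducible factor of $\rho(\Pi')$ is arithmetic. This provides the adjoint group $\bG$. It is canonically determined by the commensurability class of the lattice: it is the Zariski closure of $\rho(\Pi')$ in the unit group of the finite dimensional $\Q$-algebra spanned by $\rho(\Pi')$ in $\operatorname{End}(\mathfrak s)$. Hence $\tau$ and $\Lambda$ act on $\bG$ by commuting $\Q$-automorphisms. After shrinking $\Lambda$ we have $\rho(\Lambda)\subset\bG^\tau(\Q)$. The last assertion now follows from Lemma \ref{lem-H}(2) and Proposition \ref{prop-kernel}. The homomorphism is defined over $\Q$ because $\Lambda$ is Zariski dense. \qed

\section{Real points}\label{sec-real}

\subsection{}
It remains to prove that the image of $\bH$ is normal in $(\bG^\tau)^0$. Replace $Y$ by a finite cover as in \S\ref{subsec-lift}, so that $\Delta=\rho(\Pi)$ is a neat subgroup of $\bG(\Q)\cap\bG(\R)^0$. We keep the same group $L$. By \cite{Bo} the map $h$ induces a dominant real morphism
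\[ \phi:Y\longrightarrow S=\Delta\bs\cD. \]
It carries $M$ into $T=\Delta^\tau\bs\cD^\tau$. We must exclude the possibility that $\phi(M)$ is merely a neighborhood of a smaller locally symmetric space.

\begin{lem}\label{lem-constant}
The sheaves $R^i\phi_!\F_2$ are locally constant on $S(\C)$. In particular $\phi$ is surjective.
\end{lem}

\subsection{Proof}
For each $\Pi'$ there is a map $\phi':\Pi'\bs\wt Y\to\rho(\Pi')\bs\cD$. If $\mathcal L$ is a local system of finite $\F_2$-vector spaces on $\Pi'\bs\wt Y$, let $\mathcal R^i(\mathcal L)$ be the pullback to $\cD$ of $R^i\phi'_!\mathcal L$. Call an open ball in $\cD$ {\it good for $\Pi'$} if every $\mathcal R^i(\mathcal L)$ is constant on it.

This notion does not depend on $\Pi'$. It suffices to compare $\Pi'$ with a normal subgroup $\Pi''$. If $q$ is the corresponding covering, then
\[ \mathcal R^i(q_*\mathcal L)=\bigoplus_\delta\mathcal R^i(\delta^*\mathcal L), \]
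where $\delta\in\Pi'$ runs over representatives for $\rho(\Pi')/\rho(\Pi'')$. So a ball which is good for $\Pi'$ is good for $\Pi''$. Conversely, every local system on $\Pi'\bs\wt Y$ has a right resolution by local systems of the form $q_*\mathcal L$. Constant sheaves on a ball are closed under kernels, cokernels and extensions, so a ball which is good for $\Pi''$ is good for $\Pi'$.

The union of the good balls is therefore invariant under $\rho(L)$. Its complement is closed, so it is invariant under the transitive group $\overline G$. Good balls exist, because $\phi$ is a topological fiber bundle over a dense open set \cite{Ve}. Hence they cover $\cD$. \qed

\begin{prop}\label{prop-index}
The image of $\pi_1(M)$ has finite index in $\Delta^\tau$.
\end{prop}

\subsection{Proof}
The involution $\tau$ preserves each fiber of $\phi^{-1}(T)\to T$. Let $\mathcal C^i$ be the equivariant direct image with compact supports. It is the sheaf on $T$ whose stalk at $t$ is the $\tau$-equivariant cohomology $H^i_{c,\tau}(\phi^{-1}(t),\F_2)$. By Lemma \ref{lem-constant} and the spectral sequence
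\[ H^a\bigl(\Z/2,\,R^b\phi_!\F_2|T\bigr)\Longrightarrow\mathcal C^{a+b}, \]
each $\mathcal C^i$ is locally constant. The part of a fiber on which $\tau$ acts freely has no equivariant cohomology in degrees above $2\dim Y$. So for $i>2\dim Y$, restriction to the real points is an isomorphism
\[ \mathcal C^i\cong\bigoplus_bR^b\bigl(\phi|Y(\R)\bigr)_!\,\F_2\big|T. \]
Since $M$ is open and closed in $Y(\R)$, the sheaf $R^b(\phi|M)_!\F_2$ is a direct summand of $\mathcal C^i$. Thus it is locally constant of finite rank.

Factor $\phi|M$ as a map $\psi:M\to T'$ followed by a covering $T'\to T$, where $T'=\rho(\pi_1(M))\bs\cD^\tau$. Over a ball in $T$, the sheaf $R^b(\phi|M)_!\F_2$ is the direct sum of the restrictions of $R^b\psi_!\F_2$ to the sheets of $T'$. Hence $R^b\psi_!\F_2$ is locally constant on the connected manifold $T'$. Since $M$ is Zariski dense and $\phi$ is dominant, some fiber of $\psi$ is a nonempty manifold. If $b$ is its dimension then $R^b\psi_!\F_2$ is nonzero on every sheet. So the number of sheets is finite. \qed

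\subsection{Proof of Theorem \ref{thm-main}}\label{subsec-mainproof}
One direction was proved in \S\ref{subsec-pairs}. For the other, let $\mathbf A$ be the identity component of the Zariski closure of $\Delta^\tau$. The group $\bG^\tau(\Q)$ commensurates $\Delta^\tau$, so $\mathbf A$ is normal in the reductive group $(\bG^\tau)^0$. By Borel's density theorem, the image of $\bH$ is the identity component of the Zariski closure of $\rho(\Gamma)$. It is normal in $\mathbf A$, by Definition \ref{def-model} and Proposition \ref{prop-index}. It is therefore a product of simple factors of $(\bG^\tau)^0$, and $\bH$ occurs in $(\bG,\tau)$. Statement (1) holds for the map $hj$, and (2) is Proposition \ref{prop-index}.

Suppose that $\wt M=D$. As $\Lambda$ is dense in $\bH(\R)$, the map $hj:D\to\cD^\tau$ is $\bH(\R)$-equivariant. The action on $\cD^\tau$ is proper and the stabilizers in $D$ are maximal compact. So $hj$ is a diffeomorphism onto a closed orbit. This orbit has interior points, hence it is all of $\cD^\tau$. Thus $\dim Y=\dim S$. By Lemma \ref{lem-constant}, every fiber of $\phi$ is finite of cardinality $\deg\phi$. Zariski's main theorem then shows that $\phi$ is finite and \'etale. \qed

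\section{The special linear group}\label{sec-SL}

\subsection{}
Write $\bH=\Res_{F/\Q}\bH_1$, where $F$ is a number field and $\bH_1$ is absolutely almost simple.

\begin{thm}\label{thm-fields}
If $\bH$ has a real algebraic model, then $F$ has degree $1$, $2$ or $4$ over a totally real subfield, and degree $4$ is needed only for type $A_1$. Moreover:
\begin{enumerate}
\item If $\bH_1=\mathbf{SL}(n)$ with $n\ge3$, a model exists if and only if $F$ is totally real or CM.
\item If $\bH_1=\mathbf{SL}(2)$, a model exists if and only if $F$ has degree at most $2$ over a totally real field, or is a totally imaginary quartic extension of one.
\item If $D$ is hyperbolic $3$-space, a model exists if and only if $F$ is quadratic over a totally real field.
\item If $\bH=\mathbf{SL}(n)$ over $\Q$, with $n=3$ or $n\ge5$, then for each $m\ge 1$ every model has a finite \'etale cover with a surjective real morphism to $\Gamma(4m)\bs\mathfrak h_n$. Here the real structure is $Z\mapsto-\overline Z$.
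\end{enumerate}
\end{thm}

For example the Weeks manifold, whose invariant trace field is cubic, has no model. We prove the necessity of these conditions first. The models are constructed in \S\S\ref{subsec-classical} and \ref{subsec-quartic}.

\subsection{}
We now write $\mathfrak g$ and $\mathfrak h$ for the Lie algebras of $\bG$ and $\bH$. The anti-holomorphic involutions of the simple Hermitian Lie algebras were classified by Jaffee \cite{Ja} and Leung \cite{Le}. Their fixed algebras are as follows, where an entry is omitted if its indices are not integers.
\[
\begin{array}{l|l}
\mathfrak{su}(p,q)&\mathfrak{so}(p,q),\quad\mathfrak{sp}(p/2,q/2),\quad\mathfrak{sl}(p,\C)\oplus\R\ \ (p=q)\\
\mathfrak{sp}(2r,\R)&\mathfrak{sl}(r,\R)\oplus\R,\quad\mathfrak{sp}(r,\C)\ \ (r\text{ even})\\
\mathfrak{so}^*(2r)&\mathfrak{so}(r,\C),\quad\mathfrak{sl}(r/2,\mathbb H)\oplus\R\\
\mathfrak{so}(r,2)&\mathfrak{so}(k,1)\oplus\mathfrak{so}(l,1)\ \ (k+l=r)\\
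\mathfrak e_{6(-14)}&\mathfrak{sp}(2,2),\quad\mathfrak f_{4(-20)}\\
\mathfrak e_{7(-25)}&\mathfrak{sl}(4,\mathbb H),\quad\mathfrak e_{6(-26)}\oplus\R
\end{array}
\]
Recall that $\mathfrak{su}(2,2)\cong\mathfrak{so}(4,2)$ and $\mathfrak{so}^*(8)\cong\mathfrak{so}(6,2)$. So every entry with more than one simple ideal appears in the fourth row, with $k,l\ge2$.

\subsection{Proof of necessity}
By Theorem \ref{thm-main}, $\bH$ occurs in a pair $(\bG,\tau)$. After discarding factors we may assume that $\tau$ permutes the $\Q$-simple factors of $\bG$ transitively. The simple real factors of $\bG$ are compact or Hermitian, hence none is complex. So the centroid $E$ of $\mathfrak g$ is a product of totally real fields, and $F_0=E^\tau$ is a totally real field.

If $E\ne F_0$ then $\mathfrak g^\tau$ is an absolutely simple $F_0$-form of $\mathfrak g$. In this case $F=F_0$ and $D$ is Hermitian.

Suppose that $E=F_0$. Then $\mathfrak h$ is an $F_0$-ideal of $\mathfrak g^\tau$, so $F\supset F_0$. Let $v$ be a real place of $F_0$ at which $\mathfrak h_v$ is not compact. Then $\mathfrak h_v$ is an ideal in an entry of the table. The complexification of $\mathfrak h_v$ has $[F:F_0]$ simple ideals, which are conjugate under the Galois group of $F_0$. So they are isomorphic and have the same Dynkin index in $\mathfrak g_v\otimes\C$. This excludes $\mathfrak h_v=\mathfrak{so}(3,1)\oplus\mathfrak{so}(2,1)$, for which the indices are $1,1,2$. There remain three possibilities:
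\begin{itemize}
\item $\mathfrak h_v$ is simple, and $F\otimes_v\R$ is $\R$ or $\C$;
\item $\mathfrak h_v=\mathfrak{so}(k,1)\oplus\mathfrak{so}(k,1)$ with $k\ne3$, and $F\otimes_v\R=\R\times\R$;
\item $\mathfrak h_v=\mathfrak{so}(3,1)\oplus\mathfrak{so}(3,1)$, and $F\otimes_v\R=\C\times\C$.
\end{itemize}
This proves the first assertion, and the necessity in (3). For $\mathbf{SL}(n)$ the list applies at every real place of $F_0$, and for $n\ge3$ only its first case can occur. This gives the necessity in (1) and (2).

In case (4) we have $E=F_0=\Q$, and the table forces $\mathfrak g_\R=\mathfrak{sp}(2n,\R)$ and $\mathfrak g^\tau=\mathfrak{sl}(n,\Q)\oplus\mathfrak z$ with $\dim\mathfrak z=1$. Over $\C$, the $(-1)$-eigenspace of $\tau$ is the sum of the symmetric squares of the standard representation and of its dual. These are not isomorphic and $\mathfrak{sl}(n,\Q)$ is split, so both summands are defined over $\Q$. Hence $\mathfrak z$ acts on them by rational scalars. It follows that $\bG$ is split and that $\tau$ is conjugation by $\left(\begin{smallmatrix}-I&0\\0&I\end{smallmatrix}\right)$, which is the involution of \cite{GT1}. On a further finite cover of $Y$, the group $\Delta$ lies in $\Gamma(4m)$. This proves (4). \qed

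\subsection{Degrees one and two}\label{subsec-classical}
By \S\ref{subsec-pairs}, to construct a model it is enough to give $\mathfrak g$ and $\tau$. If $F$ is totally real take $\mathfrak g=\mathfrak{sp}(2n,F)$. If $F$ is CM take the Lie algebra of the special unitary group of the skew-Hermitian form $\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$ on $F^{2n}$. In both cases let $\tau$ be conjugation by $\left(\begin{smallmatrix}-I&0\\0&I\end{smallmatrix}\right)$. It acts on each factor of $\cD$ by $Z\mapsto-{}^t\overline Z$, and the derived algebra of $\mathfrak g^\tau$ is $\mathfrak{sl}(n,F)$.

Now let $F$ be quadratic over a totally real field $F_0$, and let $\bH$ be as in (2) or (3). By \cite[\S15.B]{KMRT}, $\mathfrak h$ is the space of skew elements in a central simple $F_0$-algebra $\mathcal A$ of degree $4$ with an orthogonal involution. At each real place $v$, the algebra $\mathfrak h_v$ is $\mathfrak{so}(2,2)$, $\mathfrak{so}(3,1)$ or $\mathfrak{so}(4)$. It is never $\mathfrak{so}^*(4)=\mathfrak{sl}(2,\R)\oplus\mathfrak{su}(2)$, so $\mathcal A_v$ is split. Let $\mathfrak g$ be the special unitary Lie algebra of $\mathcal A\otimes F_0(\sqrt{-1})$, and let $\tau$ be conjugation of $\sqrt{-1}$. At each real place we obtain the pair $\mathfrak{so}(p,q)\subset\mathfrak{su}(p,q)$, as required. In case (3) the domain $\cD$ is the complex $3$-ball and $\cD^\tau=D$.

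\subsection{Degree four}\label{subsec-quartic}
The Lie algebras used here are of the kind which Allison \cite{Al} constructs from quartic algebras. Let $V_1,\ldots,V_4$ be copies of the symplectic plane over $\Q$. The space $W=(V_1\otimes V_2)\oplus(V_3\otimes V_4)$ carries a symmetric form. Let $\tau$ be conjugation by $1\oplus(-1)$. Its eigenspaces in $\mathfrak{so}(W)$ are
\[ \mathfrak l=\bigoplus_{i=1}^4\mathfrak{sl}(V_i)\qquad\text{and}\qquad\mathfrak m=V_1\otimes V_2\otimes V_3\otimes V_4. \]
The symmetric group $\mathfrak S_4$ acts on both by permuting the $V_i$. It preserves the bracket of $\mathfrak l$ and the action of $\mathfrak l$ on $\mathfrak m$. It also preserves the Killing form, which is the same multiple of the trace form on each $\mathfrak{sl}(V_i)$ and is a multiple of the product of the four symplectic forms on $\mathfrak m$. These data determine the bracket $\mathfrak m\times\mathfrak m\to\mathfrak l$. So $\mathfrak S_4$ acts by automorphisms of $\mathfrak{so}(W)$ which commute with $\tau$.

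Let $F$ be a totally imaginary quartic extension of a totally real field $F_0$. Twist $\mathfrak{so}(W)\otimes F_0$ by the homomorphism $\Gal(\overline F_0/F_0)\to\mathfrak S_4$ which defines $F$. The result is an $F_0$-Lie algebra $\mathfrak g$ with an involution $\tau$ such that $\mathfrak g^\tau=\mathfrak{sl}(2,F)$.

At a real place $v$ of $F_0$, complex conjugation maps to a conjugate of $(12)(34)$. The action of $(12)(34)$ is induced by the isometry of $W$ which exchanges the two tensor factors in each summand. Twisting by this isometry turns each summand into the space of Hermitian $2\times2$ matrices with the determinant form, whose signature is $(1,3)$. Hence
\[ (\mathfrak g_v,\mathfrak g_v^\tau)\cong\bigl(\mathfrak{so}(2,6),\ \mathfrak{so}(1,3)\oplus\mathfrak{so}(1,3)\bigr). \]
The map $1\oplus(-1)$ reverses the orientation of the positive plane spanned by a positive vector in each summand. So $\tau$ is anti-holomorphic, and $\Res_{F/\Q}\mathbf{SL}(2)$ occurs in a Hermitian pair with $\cD^\tau=D$. This completes the proof of Theorem \ref{thm-fields}. \qed

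\begin{thebibliography}{KMRT}

\bibitem[Al]{Al} B. Allison, Lie algebras of type $D_4$ over number fields, Pacific J. Math. 156 (1992).

\bibitem[BKT]{BKT} B. Bakker, B. Klingler and J. Tsimerman, Tame topology of arithmetic quotients and algebraicity of Hodge loci, J. Amer. Math. Soc. 33 (2020).

\bibitem[Bi]{Bi} C. Birkar, Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. 193 (2021).

\bibitem[Bo]{Bo} A. Borel, Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem, J. Differential Geom. 6 (1972).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).

\bibitem[CT]{CT} J. Carlson and D. Toledo, Harmonic mappings of K\"ahler manifolds to locally symmetric spaces, Publ. Math. IH\'ES 69 (1989).

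\bibitem[De]{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[FW]{FW} B. Farb and S. Weinberger, Isometries, rigidity and universal covers, Ann. of Math. 168 (2008).

\bibitem[Fr]{Fr} S. Frankel, Locally symmetric and rigid factors for complex manifolds via harmonic maps, Ann. of Math. 141 (1995).

\bibitem[FGSW]{FGSW} X. Fu, B. Guo, J. Song and J. Wang, Fundamental groups of Calabi--Yau spaces, arXiv:2610.09269.

\bibitem[Ge]{Ge} A. Geng, When are radicals of Lie groups lattice-hereditary?, New York J. Math. 21 (2015).

\bibitem[GT1]{GT1} M. Goresky and Y. S. Tai, The moduli space of real abelian varieties with level structure, Compositio Math. 139 (2003).

\bibitem[GT2]{GT2} M. Goresky and Y. S. Tai, Anti-holomorphic multiplication and a real algebraic modular variety, J. Differential Geom. 65 (2003).

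\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties, Duke Math. J. 165 (2016).

\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor and J. Thorne, On the rigid cohomology of certain Shimura varieties, Res. Math. Sci. 3 (2016).

\bibitem[Ja]{Ja} H. Jaffee, Real forms of hermitian symmetric spaces, Bull. Amer. Math. Soc. 81 (1975); Anti-holomorphic automorphisms of the exceptional symmetric domains, J. Differential Geom. 13 (1978).

\bibitem[Ka]{Ka} D. Kazhdan, On arithmetic varieties II, Israel J. Math. 44 (1983).

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, {\it The Book of Involutions}, Amer. Math. Soc., 1998.

\bibitem[Kob]{Kob} S. Kobayashi, {\it Hyperbolic Complex Spaces}, Springer, 1998.

\bibitem[KN]{KN} S. Kobayashi and K. Nomizu, {\it Foundations of Differential Geometry I}, Interscience, 1963.

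\bibitem[Kol]{Kol} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[Le]{Le} D. Leung, Reflective submanifolds IV. Classification of real forms of Hermitian symmetric spaces, J. Differential Geom. 14 (1979).

\bibitem[Ma]{Ma} G. Margulis, {\it Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[Mo1]{Mo1} T. Mochizuki, A characterization of semisimple local system by tame pure imaginary pluri-harmonic metric, arXiv:math/0402122.

\bibitem[Mo2]{Mo2} T. Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic bundles and an application, Ast\'erisque 309 (2006).

\bibitem[Na]{Na} A. Nadel, Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle, Ann. of Math. 132 (1990).

\bibitem[OA1]{OA1} OpenAI, Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs, preprint, 2026, github.com/openai/math.

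\bibitem[OA2]{OA2} OpenAI, Log abundance in characteristic zero, preprint, 2026, github.com/openai/math.

\bibitem[OA3]{OA3} OpenAI, The abelianity conjecture for special compact K\"ahler manifolds, preprint, 2026, github.com/openai/math.

\bibitem[PS]{PS} I. Piatetski-Shapiro and I. Shafarevich, Galois theory of transcendental extensions and uniformization, Izv. Akad. Nauk SSSR Ser. Mat. 30 (1966).

\bibitem[PrS]{PrS} Yu. Prokhorov and C. Shramov, Jordan property for Cremona groups, Amer. J. Math. 138 (2016).

\bibitem[Ra]{Ra} M. S. Raghunathan, {\it Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem[Sc]{Sc} P. Scholze, On torsion in the cohomology of locally symmetric varieties, Ann. of Math. 182 (2015).

\bibitem[Sh]{Sh} G. Shimura, On the real points of an arithmetic quotient of a bounded symmetric domain, Math. Ann. 215 (1975).

\bibitem[Ve]{Ve} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, Invent. Math. 36 (1976).

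\end{thebibliography}

\end{document}
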